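\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\renewcommand{\paragraph}[1]{\smallskip\noindent\textbf{#1}~~}
\newcommand{\code}[1]{{\normalfont\texttt{#1}}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\lev}{\mathrm{level}}
\newcommand{\lead}{\mathrm{leader}}
\newcommand{\tops}{\mathrm{top}}
\newcommand{\tm}{\mathrm{time}}

\begin{document}

\title{Incremental Cycle Detection Needs Superlinear Time and Is Harder than Dead State Detection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Incremental Cycle Detection Needs Superlinear Time}
\institute{}
\maketitle

\begin{abstract}
Cycles, strongly connected components (SCCs) and dead states of a directed graph can all be found in linear time once the whole graph is known. Lazy verification procedures need the same information while the graph is still growing. We prove that for cycles and SCCs this cannot be done at the offline cost. Reporting the first cycle among $m$ edge insertions requires $\Omega(m\log\log m)$ total time on sparse graphs. The bound is unconditional. It holds in the cell-probe model, even for randomized algorithms with error probability $1/\log\log m$, and constant error weakens it by only a $\log\log\log m$ factor. To our knowledge, this is the first superlinear lower bound for incremental cycle detection that does not restrict how the algorithm works. It carries over to on-the-fly emptiness checking of B\"uchi automata and tree automata.

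\medskip

Dead state detection in the guided incremental digraphs of Stanford and Veanes is provably easier. We solve it in $O(m+n\sqrt{\log n}\,\log\log n)$ expected time for $n$ states. At $m=n\log^{2/3}n$, for example, dead states take linear time, while SCC maintenance takes $\Omega(m\log\log m)$.
\end{abstract}

\section{Introduction}

A procedure that builds a state space lazily should stop as soon as the explored part decides the question. It must therefore analyze a graph that keeps changing. Has an accepting loop appeared? Have the ordering constraints become circular? Is there a state that can no longer lead to acceptance? On a fixed graph, one depth-first search answers each of these questions~\cite{Tar72}. This paper asks whether answering them after every update must cost asymptotically more than answering them once.

\paragraph{Motivating applications.}
Stanford and Veanes~\cite{SV23} met this question in a regex solver, which has to recognize empty derivatives as early as possible. They observed that no known incremental algorithm for their task is as fast as offline search. They also proposed to extend the lazy approach to LTL model checking and to termination and liveness analysis. Those applications depend on finding cycles. Incremental cycle detection is also a basic problem in its own right, with uses in pointer analysis, circuit evaluation and deadlock detection~\cite{HKMST12}.

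\paragraph{Prior work.}
For $m$ insertions, the total time for cycle detection has fallen from $O(m^{3/2})$~\cite{HKMST12,BFGT16} through $\tilde O(m^{4/3})$~\cite{BC18,BK20} to $m^{1+o(1)}$~\cite{CKLMP24}. The last bound also holds for SCC maintenance. For dead states, Stanford and Veanes introduced \emph{guided incremental digraphs} (GIDs), in which a state can be declared to have received all its outgoing edges, and they achieved $O(m\log m)$. They showed that their problem reduces to SCC maintenance and noted that no converse reduction is apparent.

Much less is known from below. The existing lower bounds restrict the algorithm, concern the cost of a single operation, or rely on additional queries (Section~\ref{sec:rw}). None of them excludes an $O(m)$-time algorithm for incremental cycle detection.

\paragraph{This paper.}
We exclude such an algorithm. The main difficulty is that the problem has almost no output: the answer is ``acyclic'' after every insertion but possibly the last. Moreover, the standard hard instance for dynamic graphs, due to P\u{a}tra\c{s}cu and Demaine~\cite{PD06}, repeatedly deletes edges. Our proof adapts their instance using two ideas.

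First, we simulate deletions by refining a hidden topological order. Every state has a position whose digits are chosen one at a time. Once the head of an edge receives a larger digit than its tail, the edge is satisfied whatever the later digits are. It then constrains the future no more than a deleted edge would.

Second, we extract information from the answer ``acyclic''. Some of our edges only just avoid closing a cycle, so an algorithm that accepts them must know a digit at the far end of a path. One digit is far less than a memory word. However, the digits are unpredictable, and we show that a small set of memory cells that serves many choices of digits must reveal where the paths end.

\paragraph{Contributions.}
For graphs with $n$ states and $m$ updates, we prove the following.
\begin{itemize}
\item Incremental cycle detection, and hence SCC maintenance, requires total time $\Omega(m\log\log n)$ whenever $n\le m\le n\log^{1-\varepsilon}n$. This is the main result. (Section~\ref{sec:lower})
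\item Live and dead states in a GID can be detected in $O(m+n\sqrt{\log n}\,\log\log n)$ expected time. Together, the two bounds show that the reduction of~\cite{SV23} has no converse. (Section~\ref{sec:alg})
\item On-the-fly emptiness checking of B\"uchi automata and of tree automata requires superlinear time when the checker does not choose the exploration order. (Section~\ref{sec:app})
\end{itemize}
Section~\ref{sec:gid} gives the definitions. Sections~\ref{sec:rw} and~\ref{sec:concl} discuss related work and the gaps that remain.

\section{Guided Incremental Digraphs}
\label{sec:gid}

\subsection{Problem Statement}

Throughout, $n$ and $m$ are upper bounds on the numbers of states and updates, and the algorithm knows both. Logarithms are binary, and $[M]=\{1,\dots,M\}$.

\begin{definition}[\cite{SV23}]
A \emph{GID} is a sequence of updates of three kinds. The update $\code{E}(u,v)$ inserts an edge, $\code{T}(u)$ makes $u$ \emph{terminal}, and $\code{C}(u)$ makes $u$ \emph{closed}. Neither $\code{E}(u,v)$ nor $\code{T}(u)$ may follow $\code{C}(u)$. A state is \emph{live} if it reaches a terminal state. It is \emph{dead} if every state it reaches, including itself, is closed and not terminal. \emph{State classification} asks us to report each state at the update that makes it live or dead.
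\end{definition}

\begin{definition}
In \emph{incremental cycle detection}, the input is a sequence of distinct edges, every proper prefix of which is acyclic. After each insertion the algorithm answers ``acyclic'' or ``cycle''. It has \emph{error} $\eta$ if, on every input, each individual answer is wrong with probability at most $\eta$.
\end{definition}

Our lower bound uses the \emph{cell-probe model} with word size $w=\Theta(\log n)$. Between updates, the algorithm keeps all its data in $w$-bit memory cells. It pays one unit for each \emph{probe}, that is, each read or write of a cell. Computation is free, as is access to a random string that is fixed for the whole run. Lower bounds in this model apply to the word RAM, which is the model for our algorithm.

\subsection{Existing Approaches}

An algorithm \emph{maintains SCCs} if, among other things, it can tell in constant time whether two states share a component. Such an algorithm detects cycles: after inserting $(u,v)$, compare the components of $u$ and $v$. It also solves state classification within the same time bound~\cite[Proposition~1]{SV23}.

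The faster approach of~\cite{SV23} does not compute all SCCs. Live states are found by a backward search that visits each edge once. For each undecided closed state, one path to a state that is not closed is kept as evidence that it is not dead. These paths form a \emph{successor forest}, and a cycle is contracted only if it would arise inside that forest. We reuse this design in Section~\ref{sec:alg}.

\section{Lower Bound}
\label{sec:lower}

\begin{theorem}
\label{thm:lower}
Fix $0<\varepsilon\le1$ and let $n\le m\le n\log^{1-\varepsilon}n$. Every algorithm for incremental cycle detection with error at most $1/\log\log n$ makes $\Omega(m\log\log n)$ probes in expectation on some acyclic input with at most $n$ states and $m$ edges. With error $1/3$, the bound is $\Omega(m\log\log n/\log\log\log n)$.
\end{theorem}

In particular, the first bound holds for deterministic and Las Vegas algorithms. The second bound follows from the first by taking a majority vote among $O(\log\log\log n)$ independent copies. We prove the first, for all sufficiently large $n$.

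\subsection{Hard Instances}

\paragraph{Parameters.}
Let $\ell$, $B$ and $D$ be the largest powers of two with
\[
\ell\le\log^{\varepsilon/4}n,\qquad B\le\log n,\qquad D^2\le\tfrac12\log\log n .
\]
Let $k=\ell\lfloor m/n\rfloor$. Then
\begin{equation}
\label{eq:small}
\ell k\log B=o(\log n),
\end{equation}
so $(B+1)^k=n^{o(1)}$. Let $M$ be the largest multiple of $B^k$ that is at most $n/(8\ell)$. Thus $kM=\Theta(m)$ and $\log M\sim\log n$.

\paragraph{States.}
The \emph{grid} consists of the states $(j,v)$ with \emph{layer} $j\in\{0,\dots,\ell\}$ and $v\in[M]$. The \emph{ruler} consists of the states $r_{a,t}$ with $0\le a\le(B+1)^k$ and $t\in[k]$. The input begins by joining the ruler states into one path, in lexicographic order of $(a,t)$. It then inserts all the edges $(j-1,v)\to(j,v)$.

To generate the rest of the input, we keep a permutation $\pi_j$ of $[M]$ for each \emph{gap} $j\in[\ell]$. It matches layer $j-1$ to layer $j$ and is initially the identity. \emph{Wire} $i$ is the sequence of states obtained by following the current permutations from $(0,i)$.

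Each grid state also has a \emph{label}, a string over $\{0,\dots,B-1\}$ that is initially empty. After $t$ stages, two properties will hold. All states on a wire have the same label, and each string of length $t$ labels exactly $M/B^t$ states of each layer. A state or wire is \emph{active} if its label contains no $0$.

\paragraph{Stages.}
There are $k$ stages. Stage $t$ works at the gap $j=j(t)$ obtained by reversing the $\log\ell$ bits of $(t-1)\bmod\ell$ and adding $1$. Let
\[
P_t=\pi_{j-1}\circ\dots\circ\pi_1
\]
at the start of the stage, so that wire $i$ passes through $(j-1,P_t(i))$. For a label $\lambda=d_1\cdots d_{t-1}$ and $c\in\{0,\dots,D\}$, put
\[
a(\lambda,c)=\sum_{s<t}d_s(B+1)^{k-s}+c\,\frac BD\,(B+1)^{k-t}.
\]
The stage has five steps.
\begin{enumerate}
\item \emph{Digits.} Choose $F_t\colon[M]\to\{0,\dots,B-1\}$ uniformly, subject to taking each value equally often on the wires of each label. Define the \emph{coarse digits} $f_t(i)=\lfloor F_t(i)D/B\rfloor$ and $g_t=f_t\circ P_t^{-1}$.
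\item \emph{Upper pins.} For each active state $(j-1,v)$, with label $\lambda$, insert the edge $(j-1,v)\to r_{a(\lambda,g_t(v)+1),t}$.
\item \emph{Lower pins.} For each active state $(0,i)$, with label $\lambda$, insert the edge $r_{a(\lambda,f_t(i)),t}\to(0,i)$.
\item \emph{Refinement.} On every wire $i$, give the \emph{raw digit} $F_t(i)$ to the states in layers $0,\dots,j-1$, and the raw digit $F_t(i)+1$ to the others. Each state appends its raw digit modulo $B$ to its label.
\item \emph{Rewiring.} Replace $\pi_j$ by a uniformly random label-preserving bijection $\Pi_t$ from layer $j-1$ to layer $j$. For each state $(j-1,v)$ that is still active, insert the edge $(j-1,v)\to(j,\Pi_t(v))$.
\end{enumerate}
Within a step, edges are inserted in increasing order of $v$ or $i$. Step~4 keeps the labels evenly distributed and breaks their agreement along wires only at gap $j$. Step~5 restores it. The number of choices for $\Pi_t$ is
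\begin{equation}
\label{eq:K}
K_t=\bigl((M/B^t)!\bigr)^{B^t},\qquad\text{and}\qquad \log K_t=(1-o(1))M\log M .
\end{equation}

The input has at most $n$ states and at most $4kM+n^{o(1)}<m$ edges. No edge is repeated: pins of different stages use different ruler states, and the ends of an edge in gap $j$ get different labels before $\pi_j$ is next replaced.

\begin{lemma}
\label{lem:acyclic}
The input is acyclic for every outcome of the random choices.
\end{lemma}

\begin{proof}
Take the $k$ raw digits of a grid state. If one of them is $0$ or $B$, replace all digits after the first such digit by $0$. The \emph{position} of the state is the result, read as a number in base $B+1$. Order the states as follows: for $a=0,1,\dots$, list $r_{a,1},\dots,r_{a,k}$, and then the grid states of position $a$ by increasing layer. We show that every edge goes forward. This is clear for the ruler.

Suppose a state is pinned in stage $t$, with label $\lambda$ and coarse digit $c$. It is active, so its position starts with the digits of $\lambda$. Its layer is smaller than $j(t)$, so the next digit lies between $cB/D$ and $(c+1)B/D-1$. Hence its position lies in $[a(\lambda,c),a(\lambda,c+1))$, and the pin goes forward.

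Finally, let $x\to y$ be an edge in gap $j$, inserted in stage $s$ (or initially, with $s=0$). At that moment $x$ and $y$ have the same label and it contains no $0$, so their first $s$ raw digits agree. They continue to get equal raw digits until the next stage $t$ with $j(t)=j$. If there is no such stage, or if they become inactive before it, their positions are equal and $x$ has the smaller layer. Otherwise their positions first differ in digit $t$, where $y$ exceeds $x$ by one.
\qed
\end{proof}

\begin{lemma}
\label{lem:tight}
If a lower pin $r_{a(\lambda,f_t(i)),t}\to(0,i)$ is replaced by $r_{a(\lambda,c),t}\to(0,i)$ with $c>f_t(i)$, then this insertion closes a cycle.
\end{lemma}

\begin{proof}
The states of an active wire were active at all earlier times, so all edges of the wire have been inserted. Follow wire $i$ to $(j(t)-1,P_t(i))$ and take its upper pin to $r_{a(\lambda,f_t(i)+1),t}$. The ruler leads from there to $r_{a(\lambda,c),t}$.
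\qed
\end{proof}

\subsection{Recovering a Permutation from Coarse Digits}

We write $H$ for Shannon entropy. The next lemma makes our second idea precise. If some information $V$ allows an almost uniformly random coloring $g$ to be pulled back through a permutation $P$, then $V$ reveals most of $P$.

\begin{lemma}
\label{lem:perm}
Let $P$ be a permutation of $[M]$, let $g\colon[M]\to\{0,\dots,D-1\}$, and let $V$ be arbitrary, all three jointly distributed. Suppose that
\[
H(g\mid P,V)\ge M\log D-\Delta\qquad\text{and}\qquad H(g\circ P\mid g,V)\le\Delta'.
\]
Then
\[
H(P\mid V)\le\frac{\log M}{\log D}\,(2\Delta+\Delta')+M(2+\log D).
\]
\end{lemma}

\begin{proof}
Let $\rho=\lfloor\log M/\log D\rfloor$. Draw $\rho$ copies of $g$ independently from its conditional distribution given $(P,V)$. Together they form a map $G\colon[M]\to\{0,\dots,D-1\}^\rho$ with
\[
\rho(M\log D-\Delta)\le H(G\mid P,V)\le H(G\mid V)\le H(G)\le\rho M\log D .
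\]
Also $H(G\circ P\mid G,V)\le\rho\Delta'$. Expanding $H(P,G\mid V)$ in two ways gives
\begin{align*}
H(P\mid V)&=H(G\mid V)-H(G\mid P,V)+H(G\circ P\mid G,V)+H(P\mid G\circ P,G,V)\\
&\le\rho\Delta+\rho\Delta'+H(P\mid G\circ P,G).
\end{align*}

Let $A=\prod_\sigma|G^{-1}(\sigma)|!$, where $\sigma$ ranges over the $D^\rho\le M$ possible values. Exactly $A$ permutations are consistent with $G$ and $G\circ P$, so the last term is at most $\Ex\log A$. The vector of sizes $|G^{-1}(\sigma)|$ takes at most $4^M$ values, and given this vector, $G$ takes at most $M!/A$ values. Hence $H(G)\le2M+M\log M-\Ex\log A$, and
\[
\Ex\log A\le2M+M\log M-\rho(M\log D-\Delta)\le M(2+\log D)+\rho\Delta .
\]
Adding the terms proves the lemma.
\qed
\end{proof}

We also need a standard estimate. Let $\varphi(x,y)=x\log(ey/x)$ for $0\le x\le y$. This function is concave, homogeneous of degree one, and nondecreasing in both arguments. For random finite sets $A_i\subseteq A_i'$, we have
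\begin{equation}
\label{eq:subset}
\sum_iH(A_i\mid A_i')\le\varphi\Bigl(\sum_i\Ex|A_i|,\ \sum_i\Ex|A_i'|\Bigr).
\end{equation}
To see this, bound each entropy by the sum of the entropies of the membership bits. A bit with mean $p$ has entropy at most $\varphi(p,1)$, and Jensen's inequality gives~\eqref{eq:subset}.

\subsection{Information Transfer}

\paragraph{Normalization.}
We may assume that the algorithm makes at most $m\log\log n$ expected probes on every acyclic input, since otherwise there is nothing to prove. Stop it after $m\log n$ probes, and answer ``cycle'' from then on. By Markov's inequality, its error is now at most $2/\log\log n\le1/D^2$.

Next, store the cells it touches in a hash table that is at most half full, using open addressing with an independent random slot sequence for each address. This multiplies the expected cost by a constant. The algorithm now uses a fixed set of $S=\Theta(m\log n)$ addresses.

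Run this algorithm on the random input above. We may assume that its expected total number of probes is at most $\Lambda=kM\log\log n$, or we are again done. From now on, all entropies are conditioned on the algorithm's random string. Write $X_t=(F_t,\Pi_t)$, and let $Z_t$ be the list of all labels after stage $t$. The list $Z_t$ determines $Z_s$ for $s\le t$. By~\eqref{eq:small},
\begin{equation}
\label{eq:Z}
H(Z_k)\le(\ell+1)Mk\log B=o(M\log M).
\end{equation}

\paragraph{Blocks.}
For each \emph{scale} $L\in\{1,2,4,\dots,\ell/2\}$, divide the stages into consecutive \emph{blocks} of length $2L$. Fix a block, with first half $I$ and second half $J$, and write $X_{<I}$ for the choices made before it. Define
\begin{itemize}
\item $W$, the set of cells probed during $I$;
\item $T\subseteq W$, the set of cells probed during both $I$ and $J$;
\item $U$, consisting of $W$, $T$, and the contents of $T$ at the end of $I$;
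\item $V_t=\bigl(X_{<I},\,U,\,Z_{t-1},\,(\Pi_s)_{s\in J,\,s<t}\bigr)$ for each $t\in J$.
\end{itemize}

\begin{lemma}
\label{lem:decode}
For each $t\in J$, we have $H(f_t\mid g_t,V_t)\le3M$.
\end{lemma}

\begin{proof}
We reveal $f_t(1),f_t(2),\dots$ in order. The labels $Z_{t-1}$ identify the inactive wires. There are at most $Mk/B$ of them, so they contribute at most $(Mk/B)\log D\le M$ bits.

Let $i$ be an active wire with label $\lambda$. From $V_t$, $g_t$ and $f_t(1),\dots,f_t(i-1)$, we know every insertion from the start of $J$ up to, but excluding, the lower pin of $i$. We also know the memory at the start of $J$, except on $W\setminus T$: the contents of $T$ are given, and cells outside $W$ did not change during $I$. The real run does not probe $W\setminus T$ during $J$, so we can replay it up to this pin.

For each $c\in\{0,\dots,D-1\}$, simulate the insertion $r_{a(\lambda,c),t}\to(0,i)$ on a separate copy of the memory. Abandon the simulation if it probes $W\setminus T$. A simulation that is not abandoned gives the algorithm's true answer on that input. Accept $c$ if the answer is ``acyclic'', and guess that $f_t(i)$ is the largest accepted value, or $0$ if there is none.

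The simulation for $c=f_t(i)$ is part of the real run and is never abandoned. By Lemma~\ref{lem:acyclic}, it is accepted unless the algorithm errs. By Lemma~\ref{lem:tight}, a larger $c$ is accepted only if the algorithm errs. These at most $D$ inputs do not depend on the algorithm's random string, so the guess is wrong with probability at most $1/D$. By Fano's inequality, $f_t(i)$ contributes at most $1+(\log D)/D\le2$ bits.
\qed
\end{proof}

\begin{lemma}
\label{lem:upper}
For each block,
\[
\sum_{t\in J}H(P_t\mid V_t)\le\frac{2\log M}{\log D}\,H(T\mid W)+o(LM\log M).
\]
\end{lemma}

\begin{proof}
Given $X_{<t}$, the function $g_t$ is uniform among the functions that take each of the $D$ values equally often on each label class of layer $j(t)-1$. A class of size $s$ has at least $D^s/(s+1)^D$ such assignments. Hence
\[
H(g_t\mid X_{<t})\ge M\log D-B^{t-1}D\log(M+1)\ge M\log D-M .
\]
Let $\delta_t=H(T\mid X_{<t})-H(T\mid X_{\le t})$, the mutual information between $T$ and $X_t$ given $X_{<t}$. The pair $(X_{<t},T)$ determines both $P_t$ and $V_t$, and $X_{\le t}$ determines $g_t$. Therefore
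\[
H(g_t\mid P_t,V_t)\ge H(g_t\mid X_{<t},T)\ge M\log D-M-\delta_t .
\]
The sum of the $\delta_t$ over $J$ telescopes. Since the choices before $J$ determine $W$, this sum is at most $H(T\mid W)$.

Now apply Lemma~\ref{lem:perm} with $\Delta=M+\delta_t$ and, by Lemma~\ref{lem:decode}, $\Delta'=3M$. Sum over $t\in J$. The terms that do not involve $\delta_t$ total $o(LM\log M)$, because $D\to\infty$ and $\log D=o(\log M)$.
\qed
\end{proof}

\begin{lemma}
\label{lem:lower}
For each block, $H(U)+\sum_{t\in J}H(P_t\mid V_t)\ge(1-o(1))LM\log M$.
\end{lemma}

\begin{proof}
Because of the bit reversal, the gaps $p_h$ used in $I$ and the gaps $q_h$ used in $J$ alternate: $p_1<q_1<\dots<p_L<q_L$. We claim that $X_{<I}$ and $(P_t,\Pi_t)_{t\in J}$ determine $(\Pi_s)_{s\in I}$.

Let $t\in J$ be the stage with $j(t)=q_h$. Each factor of $P_t$ was chosen before $I$, or during $J$, or during $I$ at one of the gaps $p_1,\dots,p_h$. By induction on $h$, only the factor at $p_h$ is unknown. All factors are permutations, so we can solve for it. This proves the claim.

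Given all earlier choices and $F_t$, the permutation $\Pi_t$ is uniform on $K_t$ values. Given $Z_k$, it has at most $K_t$ possible values. Reveal $Z_k$, then $U$, and then $P_t$ and $\Pi_t$ for each $t\in J$ in order. By the claim and the chain rule,
\begin{align*}
\sum_{t\in I\cup J}\log K_t&\le H\bigl((\Pi_t)_{t\in I\cup J}\mid X_{<I}\bigr)\\
&\le H(Z_k)+H(U)+\sum_{t\in J}\bigl(H(P_t\mid V_t)+\log K_t\bigr).
\end{align*}
The lemma follows from~\eqref{eq:K} and~\eqref{eq:Z}.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:lower}]
Choose a constant $\gamma$ with $w\le\gamma\log M$, and let $\beta=1/(4(6+\gamma))$. Fix a scale, and let all sums range over its $k/(2L)$ blocks. We claim that $\sum\Ex|T|>\beta kM$.

Suppose not. Since $\sum\Ex|W|\le\Lambda$, estimate~\eqref{eq:subset} gives
\begin{align*}
\sum H(W)&\le\varphi(\Lambda,kS)=O\bigl(kM(\log\log n)^2\bigr),\\
\sum H(T\mid W)&\le\varphi(\beta kM,\Lambda)=\beta kM\log\frac{e\log\log n}{\beta}\le3\beta kM\log D .
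\end{align*}
As $H(U)\le H(W)+H(T\mid W)+w\,\Ex|T|$, it follows that
\[
\sum H(U)\le(\beta\gamma+o(1))\,kM\log M .
\]
Sum Lemmas~\ref{lem:upper} and~\ref{lem:lower} over the blocks and divide by $kM\log M$. Their error terms are uniform over blocks and scales, so
\[
\tfrac12-o(1)\le\beta\gamma+6\beta=\tfrac14 .
\]
This contradiction proves the claim.

Charge each cell of $T$ to its first probe in $J$. The preceding probe to that cell lies in $I$, so the block is the smallest one containing both probes. Thus no probe is charged twice, even across scales. Summing over the $\log\ell$ scales, the expected number of probes is at least $\beta kM\log\ell=\Omega(m\log\log n)$.
\qed
\end{proof}

\section{Algorithm}
\label{sec:alg}

We now show that dead state detection escapes this lower bound. Call a state \emph{sealed} if it is closed and not terminal. A state is dead exactly when it reaches only sealed states. Live states are handled separately, by backward search in $O(m)$ total time.

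We make two changes to the successor forest of~\cite{SV23}. Reading edges in random order reduces the number of forest operations, and random ranks reduce the cost of each one.

\subsection{Choosing Successors}

A union-find structure groups the states into \emph{classes}. A class is \emph{marked} once its states have been reported dead. The unmarked classes form a rooted forest, in which each new state starts as a root. Every non-root class has a \emph{link}, which is an input edge from one of its states to a state of its parent.

Algorithm~\ref{alg:dead} uses four forest operations, in each of which $x$ is a root:
\begin{itemize}
\item \textsc{InTree}$(z,x)$ tests whether $z$ is in the tree of $x$.
\item \textsc{Link}$(x,z)$ makes $z$ the parent of $x$.
\item \textsc{Contract}$(z,x)$ merges the path from $z$ to $x$ into one class and returns it.
\item \textsc{Remove}$(x)$ deletes $x$, so that its children become roots.
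\end{itemize}
Each class lists its members that have unread edges, and the links made into it. A merge concatenates these lists. The children of a class are found by scanning the second list and skipping links that have become internal.

\begin{algorithm}[t]
\small
\caption{Dead state detection, called when state $s$ becomes sealed.}
\label{alg:dead}
\begin{algorithmic}[1]
\State put the edges out of $s$ in uniformly random order; $\code{Pending}\gets\{\code{find}(s)\}$
\While{\code{Pending} is nonempty}\Comment{one round}
  \State $\code{Dying}\gets\varnothing$
  \ForAll{$x\in\code{Pending}$} \Call{Settle}{$x$}
  \EndFor
  \State $\code{Pending}\gets$ the children of the classes in \code{Dying}
  \ForAll{$x\in\code{Dying}$} report the states of $x$ dead; mark $x$; \Call{Remove}{$x$}
  \EndFor
\EndWhile
\Procedure{Settle}{$x$}
  \While{some $u\in x$ has an unread edge}
    \State read the next edge $(u,v)$ of $u$; $z\gets\code{find}(v)$
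    \If{$z$ is unmarked and $z\ne x$}
      \If{\Call{InTree}{$z,x$}} $x\gets{}$\Call{Contract}{$z,x$}
      \Else{} \Call{Link}{$x,z$} with link $(u,v)$; \Return
      \EndIf
    \EndIf
  \EndWhile
  \State add $x$ to \code{Dying}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Invariants.}
The code maintains three properties.
\begin{itemize}
\item \emph{Classes:} each class is strongly connected, and an unsealed state is a root class by itself.
\item \emph{Edges:} an edge that has been read is internal to a class, leads to a marked class, or is a current link.
\item \emph{Roots:} a sealed root either awaits \textsc{Settle} or belongs to \code{Dying}.
\end{itemize}
The first holds because only cycles of sealed classes are contracted. The second holds because a link ends only when it is contracted or its target is marked. The third holds because each newly sealed state, and each child of a removed class, enters \code{Pending}.

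\begin{lemma}
\label{lem:correct}
Algorithm~\ref{alg:dead} is correct. Moreover, the sequence of nonempty sets \code{Dying} that it removes depends only on the input.
\end{lemma}

\begin{proof}
Call an SCC of unmarked states a \emph{sink} if its states are sealed and all edges leaving it lead to marked states. We claim that after the calls to \textsc{Settle} in a round, \code{Dying} is exactly the set of sinks.

A class in \code{Dying} has no link and no unread edge, so it is a sink by the invariants. Conversely, start in a sink and follow links to a root. This root lies in the sink and is therefore sealed. So it belongs to \code{Dying} and is the whole sink.

The claim gives the second statement. It also shows, by induction, that every reported state is dead. When the loop ends, all roots are unsealed. Every unmarked state then reaches an unsealed state and is not dead.
\qed
\end{proof}

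\begin{lemma}
\label{lem:links}
The expected number of forest operations is $O(n\log(2+m/n))$.
\end{lemma}

\begin{proof}
There are at most $n$ contractions and $n$ removals, and each \textsc{InTree} is followed by a contraction or a link. It remains to count links. At most $n$ links end by contraction, and at most $n$ never end.

Let $\tm(v)$ be the index of the nonempty set \code{Dying} in which $v$ is marked, or $\infty$ if there is none. By Lemma~\ref{lem:correct}, it does not depend on the random orders. Call $(u,v)$ \emph{early} if $\tm(v)<\tm(u)$. Every link not yet counted is early.

An early edge never becomes internal to a class. When it is read, either its target is already marked, or it becomes a link and remains one until its target is marked. In both cases, the next edge of $u$ is read only after that target is marked. So an early edge $(u,v)$ becomes a link only if $\tm(v)$ is strictly larger than for all preceding early edges of $u$. For the $i$-th early edge in a random order, this has probability at most $1/i$. Thus $u$ contributes $O(\log(2+\deg u))$ links in expectation, and concavity gives the total.
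\qed
\end{proof}

\subsection{Implementing the Forest}

Let $h=\lceil\sqrt{\log n}\,\rceil$. Each state independently draws a \emph{rank} in $\{0,\dots,h\}$ that is at least $i$ with probability $2^{-hi}$. For a class $x$, let $\lev(x)$ be the largest rank in the subtree of $x$, and let $\tops(x)$ be the set of states of that rank in the subtree. Levels never decrease along a path to a root. Each class stores one state $\lead(x)\in\tops(x)$, whose rank gives the level.

We also keep an undirected forest \code{EF} on the states, represented by Euler Tour Trees~\cite{HK99}. These support edge insertion, edge deletion and connectivity queries in time logarithmic in the sizes of the trees involved. Every edge of \code{EF} is \emph{filed} at one class.

\paragraph{Invariants.}
For every class $x$ in the forest:
\begin{itemize}
\item \emph{Filing:} each edge filed at $x$ joins two states of $\tops(x)$.
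\item \emph{Connection:} $\tops(x)$ is connected by edges filed in the subtree of $x$.
\end{itemize}

\paragraph{Operations.}
\textsc{InTree}$(z,x)$ walks from $z$ toward its root and stops at the first class $y$ with $\lev(y)\ge\lev(x)$, if there is one. Call the visited classes of smaller level \emph{passed}. The answer is true if $y$ exists, $\lev(y)=\lev(x)$, and $\lead(x)$ and $\lead(y)$ are connected in \code{EF}.

The \textsc{Link} or \textsc{Contract} that follows first deletes all edges filed at passed classes. \textsc{Link} then sets the leader of each passed class to $\lead(x)$. If $y$ exists and has the same level as $x$, it also inserts the edge $\{\lead(x),\lead(y)\}$ and files it at $y$. \textsc{Contract} gives the merged class the leader of $x$ and the remaining filed edges of its parts. \textsc{Remove}$(x)$ deletes the edges filed at $x$.

\begin{lemma}
The operations preserve both invariants, and \textsc{InTree} is correct.
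\end{lemma}

\begin{proof}
If $z$ is in the tree of $x$, then $y$ exists and $\lead(y)\in\tops(x)$, so the answer is true. Conversely, by \emph{filing}, no edge of \code{EF} joins different trees of classes. So a true answer is correct, and the edge inserted by \textsc{Link} leaves \code{EF} a forest.

\textsc{Link} and \textsc{Contract} affect the invariants only on the path from $z$ to its root. Edges of \code{EF} join states of equal rank, so deleting edges at passed classes does not disconnect any states of rank at least $\lev(x)$. In \textsc{Link}, the top set of each passed class becomes $\tops(x)$. A class on the path with the same level as $x$ adds $\tops(x)$ to its top set, and the new edge connects the two parts. Classes of higher level keep their top sets. In \textsc{Contract}, the merged class has top set $\tops(x)$ and keeps all its edges of that rank. \textsc{Remove} changes no remaining subtree.
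\qed
\end{proof}

\begin{theorem}
\label{thm:alg}
GID state classification has a Las Vegas algorithm with expected total time $O(m+n\sqrt{\log n}\,\log\log n)$.
\end{theorem}

\begin{proof}
A passed class is either merged or raised to a higher level. At most $2n$ classes ever exist, so passing classes costs $O(nh)$ in total. Each \textsc{Link} inserts at most one edge into \code{EF}, so the number of \code{EF} calls is linear in the number of forest operations.

We next bound the sizes of the trees in \code{EF}. Each edge between states of rank $i$ lies within $\tops(x)$ for a class $x$ of level $i$ that has no proper ancestor of level $i$. These top sets are disjoint, so every nontrivial tree lies within one of them.

Let $s=\lceil6\cdot2^h\ln n\rceil$, and consider a fixed set of states. For $i<h$, the probability that its largest rank is $i$ and is shared by more than $s$ states is at most $(1-2^{-h})^s\le n^{-6}$. For $i=h$, it is at most $\binom ns n^{-s}\le1/s!\le n^{-6}$. The forest of classes evolves independently of the ranks. Each ordered pair of states is a link at most once, so $O(n^3)$ subtrees occur in the whole run. Hence, with probability $1-O(n^{-2})$, every \code{EF} call takes time $O(\log s)=O(h)$. Otherwise each call takes $O(\log n)$, which is negligible in expectation.

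Union-find costs $O(m+n\log\log n)$ in total~\cite{Tar75}. By Lemma~\ref{lem:links}, the expected time is therefore $O(m+nh\log(2+m/n))$. The second term is $O(nh\log\log n)$ if $m\le n\log n$, and $O(m)$ otherwise.
\qed
\end{proof}

\begin{corollary}
Let $m=\lceil n\log^cn\rceil$ for a constant $1/2<c<1$. Then GID state classification takes $O(m)$ expected time, while every Las Vegas algorithm for incremental cycle detection or SCC maintenance takes $\Omega(m\log\log m)$ expected time.
\end{corollary}

This follows from Theorems~\ref{thm:lower} and~\ref{thm:alg}. In particular, a time bound for state classification does not in general carry over to SCC maintenance.

\section{Application to B\"uchi and Tree Automata}
\label{sec:app}

One might hope to avoid Theorem~\ref{thm:lower} when edges arrive one state at a time, since this is the setting that motivates GIDs. Say that an automaton is \emph{explored} if only its initial state is known at first, and each update gives all transitions of one known state and closes that state. The order of updates is part of the input, as it is when a solver's search heuristic chooses the next state.

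An \emph{on-the-fly} checker for B\"uchi automata must report when the explored part first contains a reachable accepting cycle. For top-down automata on finite trees, it must report when the initial state becomes dead, meaning that it accepts no tree however the exploration continues.

\begin{theorem}
On automata with $N$ states and two successors per explored state, both kinds of on-the-fly checker need $\Omega(N\log\log N)$ expected probes in the worst case. This holds even with error $1/\log\log N$.
\end{theorem}

\begin{proof}
We reduce from cycle detection on the state set $[n]$ with $m=n$, where $n=\lfloor(N-1)/3\rfloor$. Represent each state $u$ by a chain of copies $u^0,u^1,\dots$. Let $s_1$ be the initial state. For $u=1,\dots,n$, explore $s_u$ and give it the successors $u^0$ and $s_{u+1}$. When the $i$-th edge out of $u$ arrives, say $(u,v)$, explore $u^{i-1}$ and give it the successors $u^i$ and $v^0$. The resulting graph has at most $N$ states, all reachable from $s_1$. It has a cycle exactly when the original graph does.

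For the B\"uchi automaton, make every state accepting. For the tree automaton, give each explored state a single binary transition to its two successors. If there is a cycle, every run from $s_1$ has an infinite branch, so $s_1$ is dead. If there is none, giving each unexplored state a leaf transition yields a finite accepting run. In both cases the checker solves cycle detection, and Theorem~\ref{thm:lower} applies.
\qed
\end{proof}

A B\"uchi checker that may explore in depth-first order runs in linear time~\cite{Cou99}. Giving up control of the exploration order therefore has an unavoidable asymptotic cost.

\section{Related Work}
\label{sec:rw}

\paragraph{Online graph algorithms.}
Earlier superlinear lower bounds apply to restricted algorithms that maintain a topological order. For example, Haeupler et al.~\cite{HKMST12} prove an $\Omega(n\sqrt m)$ bound for \emph{local} algorithms, which reorder only states between the ends of the new edge. Cycle detection need not maintain any order, and the algorithm of~\cite{CKLMP24} does not. In Section~\ref{sec:alg}, the successor forest and the use of Euler Tour Trees come from~\cite{SV23}, where the forest idea is credited to Yu Chen. Paying for searches by raising levels follows~\cite{BFGT16}, and random ranks were used for cycle detection in~\cite{CFKR13}.

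\paragraph{Cell-probe lower bounds.}
The union-find bound of Fredman and Saks~\cite{FS89} gives an inverse-Ackermann amortized bound for SCC maintenance with component queries. It says nothing about acyclic inputs. Larsen and Yu~\cite{LY23} and Ko~\cite{Ko26b} prove superlogarithmic bounds for incremental graphs that must also answer reachability queries. Ko~\cite{Ko26a} proves an $\Omega((\log n/\log\log n)^2)$ bound for incremental cycle detection with \emph{worst-case} update time. That bound does not constrain the total time, because a single expensive operation satisfies it.

The closest work in technique is that of P\u{a}tra\c{s}cu and Demaine~\cite{PD06} on fully dynamic connectivity. We take from it the grid of permutations, the bit-reversal schedule, the counting of probes by blocks, and the idea of decoding by trying possible inputs. Charging for the addresses of the transferred cells is in the spirit of richness and cell-sampling arguments~\cite{MNSW98,PTW10,WY16}. The ingredients we add are the refinement of a hidden order in place of deletions, and Lemma~\ref{lem:perm}, which recovers the permutations from tests that reveal only a few bits per wire.

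\section{Conclusion}
\label{sec:concl}

Incremental cycle detection and SCC maintenance cannot match offline search, even with randomization and even when states are explored one at a time. Dead state detection in GIDs can match it once the average degree reaches $\sqrt{\log n}\,\log\log n$.

Two questions are not settled here. We do not know whether $\log\log n$ is the true amortized cost of cycle detection. Our construction spends digits of a position that has only $O(\log n)$ bits, so a larger bound seems to need a different instance. We also prove no superlinear lower bound for dead states in sparse GIDs, where linear time remains possible.

\begin{thebibliography}{99}

\bibitem{BFGT16} Bender, M.A., Fineman, J.T., Gilbert, S., Tarjan, R.E.: A new approach to incremental cycle detection and related problems. ACM Trans. Algorithms 12(2) (2016)

\bibitem{BC18} Bernstein, A., Chechik, S.: Incremental topological sort and cycle detection in $\tilde O(m\sqrt n)$ expected total time. In: SODA (2018)

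\bibitem{BK20} Bhattacharya, S., Kulkarni, J.: An improved algorithm for incremental cycle detection and topological ordering in sparse graphs. In: SODA (2020)

\bibitem{CKLMP24} Chen, L., Kyng, R., Liu, Y.P., Meierhans, S., Probst Gutenberg, M.: Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. In: STOC (2024)

\bibitem{CFKR13} Cohen, E., Fiat, A., Kaplan, H., Roditty, L.: A labeling approach to incremental cycle detection. arXiv:1310.8381 (2013)

\bibitem{Cou99} Couvreur, J.-M.: On-the-fly verification of linear temporal logic. In: FM (1999)

\bibitem{FS89} Fredman, M.L., Saks, M.E.: The cell probe complexity of dynamic data structures. In: STOC (1989)

\bibitem{HKMST12} Haeupler, B., Kavitha, T., Mathew, R., Sen, S., Tarjan, R.E.: Incremental cycle detection, topological ordering, and strong component maintenance. ACM Trans. Algorithms 8(1) (2012)

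\bibitem{HK99} Henzinger, M.R., King, V.: Randomized fully dynamic graph algorithms with polylogarithmic time per operation. J. ACM 46(4) (1999)

\bibitem{Ko26a} Ko, Y.K.: Unconditional Boolean dynamic lower bounds from disjointness. arXiv:2610.10904 (2026)

\bibitem{Ko26b} Ko, Y.K.: Amortized cell-probe lower bounds for dynamic Boolean problems. arXiv:2611.11508 (2026)

\bibitem{LY23} Larsen, K.G., Yu, H.: Super-logarithmic lower bounds for dynamic graph problems. In: FOCS (2023)

\bibitem{MNSW98} Miltersen, P.B., Nisan, N., Safra, S., Wigderson, A.: On data structures and asymmetric communication complexity. J. Comput. Syst. Sci. 57(1) (1998)

\bibitem{PTW10} Panigrahy, R., Talwar, K., Wieder, U.: Lower bounds on near neighbor search via metric expansion. In: FOCS (2010)

\bibitem{PD06} P\u{a}tra\c{s}cu, M., Demaine, E.D.: Logarithmic lower bounds in the cell-probe model. SIAM J. Comput. 35(4) (2006)

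\bibitem{SV23} Stanford, C., Veanes, M.: Incremental dead state detection in logarithmic time. In: CAV (2023). Extended version: arXiv:2301.05308

\bibitem{Tar72} Tarjan, R.E.: Depth-first search and linear graph algorithms. SIAM J. Comput. 1(2) (1972)

\bibitem{Tar75} Tarjan, R.E.: Efficiency of a good but not linear set union algorithm. J. ACM 22(2) (1975)

\bibitem{WY16} Weinstein, O., Yu, H.: Amortized dynamic cell-probe lower bounds from four-party communication. In: FOCS (2016)

\end{thebibliography}

\end{document}
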